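# Freeness of Poisson boundaries at finite entropy, and the Poisson boundary of Thompson's group $T$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gilabert Vio, Kravaris and Silva proved that a minimal, proximal, topologically nonfree action on the circle is never the Poisson boundary of a nondegenerate random walk of finite entropy. We prove a general theorem that contains this one: for every such walk on every countable group, each element acts on the Poisson boundary either trivially or essentially freely. We then identify the Poisson boundary of Thompson's group $T$, and of a large class of piecewise projective groups, under a logarithmic moment condition. Finally, we determine which minimal proximal circle actions are the Poisson boundary of some random walk, and deduce that the finite entropy hypothesis cannot be removed.

## 1. Introduction

Throughout, $G$ is a countable group and $\mu$ is a probability measure on $G$. We call $\mu$ *nondegenerate* if its support generates $G$ as a semigroup. Its entropy is $H(\mu)$, and its Poisson boundary is $(B,\nu_B)$. The reflected measure $\check\mu(g)=\mu(g^{-1})$ has Poisson boundary $(\check B,\nu_{\check B})$.

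A group of homeomorphisms is *topologically nonfree* if some nontrivial element fixes a nonempty open set pointwise. A subgroup of $\mathrm{Homeo}_+(S^1)$ is *proximal* if every proper closed arc has images of arbitrarily small length.

### Previous results

Let $G\le \mathrm{Homeo}_+(S^1)$ be minimal, proximal and topologically nonfree. Let $\mu$ be nondegenerate, and let $\nu$ be the stationary measure on $S^1$. Gilabert Vio, Kravaris and Silva [GKS] proved two theorems.

* If $H(\mu)<\infty$, then $(S^1,\nu)$ is not the Poisson boundary. This is their main theorem.
* If $G$ is piecewise affine and the number of breakpoints has finite mean, then the breakpoint configurations of the walk converge. The resulting *breakpoint boundary* is not a quotient of $(S^1,\nu)$. This builds on work of Kaimanovich [K2] and Stankov [St].

Thompson's group $F$ has since been proved nonamenable [O, KL]. By the stabilizer argument noted in [GKS], the circle is therefore not the Poisson boundary of $T$ for any nondegenerate $\mu$. These results do not identify the Poisson boundary, and I know of no identification for any finitely supported nondegenerate walk on $T$. Mönch [Mö] identifies the boundary of a walk on a Schreier graph of $F$, but not that of the walk on the group.

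Essential freeness of the action on the Poisson boundary was known in the following cases:

* for all nondegenerate measures on torsion-free nonelementary hyperbolic groups [BHT];
* more generally, for all nondegenerate measures on groups with no nontrivial finite normal subgroup and no amenable normalish subgroup [CGS];
* for a specially constructed measure on each ICC group [EK];
* for generic measures on C\*-simple groups [A2].

On the other hand, every group that is not C\*-simple has a nonfree Poisson boundary [A1].

### New results

**Theorem 1.** *Let $G$ be any countable group and let $\mu$ be nondegenerate with $H(\mu)<\infty$. Then for every $a\in G$,*
$$\nu_B(\mathrm{Fix}_B\, a)=\nu_{\check B}(\mathrm{Fix}_{\check B}\, a)\in\{0,1\}.$$
*Consequently, almost every point of $B$ and of $\check B$ has the same stabilizer, which is an amenable normal subgroup of $G$. In particular, if $G$ has trivial amenable radical, it acts essentially freely on $B$.*

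Thus the main theorem of [GKS] needs neither the circle nor proximality.

**Corollary 2.** *Let $G$ be a countable, minimal, topologically nonfree group of homeomorphisms of a compact metrizable space $X$. Let $\mu$ be nondegenerate with $H(\mu)<\infty$, and let $\nu$ be any $\mu$-stationary probability measure on $X$. Then $(X,\nu)$ is not isomorphic to the Poisson boundary. If $(X,\nu)$ is a $\mu$-boundary, as it is in [GKS], then $G$ acts essentially freely on $B$.*

This covers, for example, Thompson's group $V$ and the Brin–Thompson groups acting on their Cantor sets.

The next theorem identifies the boundary. We write $\mathrm{Br}(g)$ for the set of breakpoints of $g$. Precise definitions are in Section 4.

**Theorem 3.** *Let $G\le\mathrm{Homeo}_+(S^1)$ be a countable group of piecewise projective (for example, piecewise affine) homeomorphisms that is minimal, proximal and topologically nonfree. Let $\mu$ be nondegenerate, with*
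$$H(\mu)<\infty,\qquad \sum_{g}\mu(g)\log\bigl(1+|\mathrm{Br}(g)|\bigr)<\infty .$$
*Then the breakpoint configurations converge almost surely, and the breakpoint boundary is the Poisson boundary of $(G,\mu)$.*

Both conditions hold for every measure on $T$ with finite first moment in a word metric. In particular, they hold for every finitely supported measure.

The last theorem concerns measures of arbitrary entropy. An action on a compact space is *strongly proximal* if the orbit closure of every probability measure contains a point mass. Proximal circle actions are strongly proximal, since one can contract arcs of almost full measure.

**Theorem 4.**

(a) *Let a countable group $G$ act minimally and strongly proximally on a compact metrizable space $X$. There are a nondegenerate $\mu$ and a $\mu$-stationary $\nu$ such that $(X,\nu)$ is the Poisson boundary if and only if some point of $X$ has amenable stabilizer. In that case $\mu$ can be chosen with full support and with a unique stationary measure on $X$.*

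(b) *There is a finitely generated, minimal, proximal, topologically nonfree group of piecewise projective circle homeomorphisms that carries a fully supported measure whose Poisson boundary is the circle.*

By (b), the main theorem of [GKS] is false without the entropy hypothesis. The same therefore holds for Theorem 1 and Corollary 2.

## 2. Notation and standard facts

Let $(g_k)_{k\in\mathbb Z}$ be the coordinates on $(G^{\mathbb Z},\mathbb P=\mu^{\mathbb Z})$. Let $\theta$ be the shift, so that $g_k\circ\theta=g_{k+1}$, and put $w_n=g_1\cdots g_n$.

A *$\mu$-boundary* is a standard Borel $G$-space equipped with the law of a random point $x$ that is a function of $(g_1,g_2,\dots)$ and satisfies $x=g_1(x\circ\theta)$ almost surely. The Poisson boundary is the maximal one. For $\check\mu$-boundaries we use the increments $(g_0^{-1},g_{-1}^{-1},\dots)$. A boundary point $x$ of either kind then satisfies
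$$x=w_n\,(x\circ\theta^n)\qquad(n\ge0).\tag{1}$$

For nondegenerate $\mu$, stationary measures are quasi-invariant, and the following facts hold.

**(F1)** Replacing $\mu$ by a convolution power of $\frac12(\delta_e+\mu)$ preserves the Poisson boundary and finiteness of entropy. See [GKS, §2].

**(F2)** (Kaimanovich [K1, §4].) Let $H(\mu)<\infty$, let $x$ be the random point of a $\mu$-boundary, and put $p_n^x(g)=\mathbb P(w_n=g\mid x)$. There is a constant $h\ge0$ such that
$$\tfrac1nH(w_n\mid x)\to h,\qquad -\tfrac1n\log p_n^x(w_n)\to h\quad\text{almost surely}.$$
The boundary is the Poisson boundary if and only if $h=0$.

**(F3)** (Deroin–Kleptsyn–Navas [DKN]; see [GKS, §2].) If $G\le\mathrm{Homeo}_+(S^1)$ is minimal and proximal, there is a unique stationary probability measure $\nu$ on $S^1$. It is nonatomic and has full support. Almost surely $w_n\nu\to\delta_\xi$ for a random point $\xi$ of law $\nu$.

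**(F4)** (Zimmer [Z]; see [AR, Corollary 5.3.33].) Almost every point of the Poisson boundary has amenable stabilizer.

## 3. The zero–one law

We condition on everything except some choices between the increments $e$ and $a$. This device is due to Erschler [E], and [GKS] use it relative to a boundary. They need the geometry of the circle to show that different choices give different products. We use the boundary of the reflected walk instead.

**Proposition 5.** *Let $\mu$ be nondegenerate with $H(\mu)<\infty$. If $\nu_B(\mathrm{Fix}_B\,a)>0$, then $\nu_{\check B}(\mathrm{Fix}_{\check B}\,a)=1$.*

*Proof.* Assume $a\ne e$. By (F1), applied to $\mu$ and $\check\mu$, we may assume $\mu(e),\mu(a)>0$. Let $\rho$ be $\mu$ conditioned on $\{e,a\}$.

Let $x_k\in B$ be the boundary point of $(g_{k+1},g_{k+2},\dots)$. Let $y_k\in\check B$ be the boundary point of $(g_k^{-1},g_{k-1}^{-1},\dots)$. Almost surely, for all $k$,
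$$x_{k-1}=g_kx_k,\qquad y_{k-1}=g_ky_k .$$
Introduce a new symbol $*$ and put
$$Y_k=\begin{cases}*&\text{if } g_k\in\{e,a\}\text{ and }ax_k=x_k,\\ g_k&\text{otherwise.}\end{cases}$$
The $\sigma$-algebra $\mathcal Z=\sigma(x_k,Y_k:k\in\mathbb Z)$ is invariant under $\theta$.

**Step 1.** *Given $\mathcal Z$, the $g_k$ are independent, and $g_k$ has law $\rho$ whenever $Y_k=*$.*

Fix $m<n$ and condition on $\mathcal O=\sigma(g_k:k\le m\text{ or }k>n)$. This fixes $x_n$, and the block $(g_{m+1},\dots,g_n)$ still has law $\mu^{n-m}$. The word $W=(Y_{m+1},\dots,Y_n)$ now determines $x_{n-1},\dots,x_m$. Indeed, $x_{k-1}=x_k$ if $Y_k=*$, and $x_{k-1}=Y_kx_k$ otherwise.

By downward induction on $k$, the blocks producing a given possible value of $W$ form exactly the product set $\prod_k S_k$. Here $S_k=\{e,a\}$ if $Y_k=*$, and $S_k=\{Y_k\}$ otherwise. So, given $\mathcal O\vee\sigma(W)$, the block has the asserted product law.

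The $\sigma$-algebra $\mathcal O\vee\sigma(W)$ determines every $x_k$ and every $Y_k$, so it contains $\mathcal Z$. The product law is $\mathcal Z$-measurable. It is therefore also the conditional law given $\mathcal Z$.

**Step 2.** *Every $y_k$ is $\mathcal Z$-measurable modulo null sets.*

Put $H_n=H(w_n\mid\mathcal Z)$, with $H_0=0$. By (F2),
$$H_n\le H(w_n\mid x_0)=o(n).$$
By shift invariance, every product of $n$ consecutive increments has conditional entropy $H_n$ given $\mathcal Z$.

Fix $r\ge1$ and let $\Gamma=(g_{-r+1},\dots,g_0)$, which has finite entropy. For $n\ge r$ put $v_n=g_{-n+1}\cdots g_0$, so that $y_0=v_n^{-1}y_{-n}$. The point $y_{-n}$ is a function of $(g_k)_{k\le -n}$. By Step 1 it is conditionally independent of $(\Gamma,v_n)$ given $\mathcal Z$. Writing $I$ for mutual information, we get
$$
\begin{aligned}
I(\Gamma;y_0\mid\mathcal Z)&\le I(\Gamma;v_n,y_{-n}\mid\mathcal Z)=I(\Gamma;v_n\mid\mathcal Z)\\
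&=H(v_n\mid\mathcal Z)-H(g_{-n+1}\cdots g_{-r}\mid\Gamma,\mathcal Z)\\
&=H_n-H_{n-r}.
\end{aligned}
$$
The last equality uses Step 1 again. Summing over $n=r,2r,\dots,Nr$ gives
$$N\,I(\Gamma;y_0\mid\mathcal Z)\le H_{Nr}=o(N).$$
Hence $I(\Gamma;y_0\mid\mathcal Z)=0$.

Since $r$ is arbitrary, $y_0$ is conditionally independent of $(g_k)_{k\le0}$ given $\mathcal Z$. But $y_0$ is a function of these variables. So it is conditionally independent of itself, and its conditional law is a point mass. Shifting gives the claim for all $k$.

**Step 3.** We have $y_{-1}=g_0y_0$, and both $y_{-1}$ and $y_0$ are $\mathcal Z$-measurable. On the event $\{Y_0=*\}\in\mathcal Z$, each of $g_0=e$ and $g_0=a$ has positive conditional probability. Thus almost surely on this event $y_{-1}=y_0$ and $y_{-1}=ay_0$, so $ay_{-1}=y_{-1}$.

The event $\{Y_0=*\}$ depends only on $(g_k)_{k\ge0}$, while $y_{-1}$ depends only on $(g_k)_{k\le-1}$. Therefore
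$$0=\mathbb P(Y_0=*,\ ay_{-1}\neq y_{-1})=\mu(\{e,a\})\;\nu_B(\mathrm{Fix}_B\,a)\,\bigl(1-\nu_{\check B}(\mathrm{Fix}_{\check B}\,a)\bigr).$$
This proves the proposition. ∎

*Proof of Theorem 1.* Apply Proposition 5 to $\mu$ and to $\check\mu$. If either fixed set has positive measure, both have full measure. The elements for which this happens form a normal subgroup $N$. Since $G$ is countable, almost every stabilizer equals $N$. By (F4), $N$ is amenable. ∎

*Proof of Corollary 2.* The support of $\nu$ is closed and invariant, so it is $X$. Let $a\ne e$ fix a nonempty open set pointwise. The complement of $\mathrm{Fix}_X\,a$ is also open and nonempty, so $0<\nu(\mathrm{Fix}_X\,a)<1$. By Theorem 1, $(X,\nu)$ is not isomorphic to $(B,\nu_B)$.

If $(X,\nu)$ is a quotient of $B$, then each element of $N$ fixes $\nu$-almost every point of $X$, and hence every point. So $N$ is trivial. ∎

## 4. The breakpoint boundary is the Poisson boundary

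In this section $G$ and $\mu$ satisfy the hypotheses of Theorem 3.

### 4.1 Configurations

An orientation-preserving homeomorphism $g$ of $S^1=\mathbb R/\mathbb Z$ is *piecewise projective* if a lift of $g$ agrees with a real Möbius map on each interval of a finite subdivision of $[0,1]$. This includes the piecewise-$\mathrm{PSL}_2(\mathbb R)$ homeomorphisms of $\mathbb{RP}^1$, after identifying $\mathbb{RP}^1$ with $\mathbb R/\mathbb Z$ by a piecewise Möbius map.

For $x\in S^1$, let $g_x^+$ and $g_x^-$ be the Möbius maps fixing $0$ such that
$$g(x+t)=g(x)+g_x^\pm(t)\qquad\text{for small }t\text{ with }\pm t\ge0 .$$
They satisfy the chain rule $(fg)^\pm_x=f^\pm_{gx}\,g^\pm_x$. Put $\mathrm{Br}(g)=\{x:g_x^+\ne g_x^-\}$. Then
$$\mathrm{Br}(g^{-1})=g\,\mathrm{Br}(g),\qquad |\mathrm{Br}(fg)|\le|\mathrm{Br}(f)|+|\mathrm{Br}(g)|.$$

The countable set $\Sigma=\bigcup_{g\in G}\mathrm{Br}(g)$ is $G$-invariant, because $x\in\mathrm{Br}(g)$ implies $fx\in\mathrm{Br}(f^{-1})\cup\mathrm{Br}(gf^{-1})$. Let $Q$ be the countable group generated by all $g_x^\pm$ with $g\in G$ and $x\in\Sigma$.

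A *configuration* is a map $C:\Sigma\to Q$. By the chain rule, $G$ acts on configurations by
$$(gC)(gx)=g_x^-\,C(x)\,(g_x^+)^{-1}.\tag{2}$$
Let $\mathbf 1$ be the configuration with constant value $1$, and put
$$\Delta(C,C')=\{x\in\Sigma:C(x)\ne C'(x)\},\qquad \operatorname{supp}C=\Delta(C,\mathbf 1).$$
Then $\Delta(gC,gC')=g\Delta(C,C')$ and $\operatorname{supp}(g\mathbf 1)=\mathrm{Br}(g^{-1})$.

The *breakpoint boundary* is $Q^\Sigma$ with the law of the pointwise limit of $w_n\mathbf 1$. We prove below that this limit exists. For piecewise affine $g$, the map $(g\mathbf 1)(y)$ is multiplication by $(g^{-1})'(y^+)/(g^{-1})'(y^-)$. After taking logarithms, this is exactly the configuration of [GKS].

**Lemma 6.** *Let $C$ have finite support, of size $s$, and suppose $gC=C$. If $g$ fixes at least $4s+3$ points of $S^1$, then $g=e$.*

*Proof.* If $x\in\mathrm{Br}(g)$, then by (2) the values $C(x)$ and $C(gx)$ cannot both be $1$. Hence $|\mathrm{Br}(g)|\le2s$. The circle is therefore a union of at most $2s+1$ half-open arcs, on each of which $g$ lifts to a single Möbius map. One of these arcs contains three fixed points.

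A lift of $g$ that has a fixed point fixes all lifts of fixed points of $g$. So the corresponding Möbius map has three fixed points, and $g$ is the identity on that arc.

Suppose $g\ne e$, and let $x$ be the right endpoint of the maximal arc of fixed points containing that arc. Then $g_x^-=1\ne g_x^+$. So $x\in\Sigma$, and (2) gives $(gC)(x)\neq C(x)$, a contradiction. ∎

### 4.2 Convergence

Let $\xi_+$ and $\xi_-$ be the random points given by (F3) for $\mu$ and $\check\mu$. They are independent and have nonatomic laws. So almost surely they are distinct and lie outside $\Sigma$.

Let $m$ be the law of $\xi_-$. Let $d$ be the arc-length metric defined by $m$, which induces the usual topology. Put
$$\eta_n=\xi_-\circ\theta^n=w_n^{-1}\xi_- .$$
This point has law $m$ and is independent of $g_{n+1}$.

By (F3), almost surely $\nu(w_n^{-1}K)\to0$ for every closed arc $K\not\ni\xi_+$. Since $\nu$ has full support and $m$ is nonatomic, also $m(w_n^{-1}K)\to0$. Taking $K$ to contain $\xi_-$, we obtain the following. Almost surely, for every neighbourhood $V$ of $\xi_+$ and every $\delta>0$,
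$$w_n\{t:d(t,\eta_n)\ge\delta\}\subset V\quad\text{for all large }n.\tag{3}$$

The next lemma is a form of Malicet's exponential contraction theorem [Ma]. We include its proof, a maximal function argument going back to Ledrappier.

**Lemma 7.** *There is $c>0$ such that, almost surely, every closed arc $K\not\ni\xi_+$ satisfies $m(w_n^{-1}K)\le e^{-cn}$ for all large $n$.*

*Proof.* For $0<\delta\le\frac12$ put
$$J_\delta(g,y)=\sup\Bigl\{\frac{m(g^{-1}I)}{m(I)}:\ I\ni y\text{ a closed arc},\ 0<m(I)\le\delta\Bigr\}.$$
In a coordinate in which $m$ is Lebesgue measure, this is a truncated maximal function of the probability measure $gm$. The weak $(1,1)$ inequality gives $m\{J_\delta(g,\cdot)>t\}\le \mathrm{const}/t$, with an absolute constant. So $\log^+J_{1/2}$ is $\mu\otimes m$-integrable. By Lebesgue differentiation, $J_\delta(g,\cdot)$ decreases to $d(gm)/dm$ almost everywhere as $\delta\downarrow0$.

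By Jensen's inequality, $\int\log\frac{d(gm)}{dm}\,dm\le0$, with equality only if $gm=m$. By proximality, $m$ is not $G$-invariant. Monotone convergence therefore gives $\delta,c>0$ with
$$\mathbb E\log J_\delta(g_1,\eta_0)<-2c.$$

Put $\Pi_n=\prod_{k=0}^{n-1}J_\delta(g_{k+1},\eta_k)$. By the ergodic theorem, almost surely $\Pi_n\le e^{-2cn}$ for large $n$. So $r=\delta/\sup_{n\ge0}\Pi_n$ is positive. By induction on $n$, every closed arc $I\ni\eta_0$ with $0<m(I)\le r$ satisfies
$$m(w_n^{-1}I)\le\Pi_n\,m(I)\le\delta\qquad(n\ge0).\tag{4}$$

Enlarge $K$ so that it has nonempty interior and contains $\xi_-$. We know that $m(w_j^{-1}K)\to0$, while $\limsup_j r\circ\theta^j>0$ by Poincaré recurrence. So for some $j$, inequality (4) for the sequence shifted by $\theta^j$ applies to $I=w_j^{-1}K$. It gives $m(w_n^{-1}K)\le e^{-2c(n-j)}$ for large $n$. ∎

**Lemma 8.** *Almost surely, $w_n\mathbf 1$ is eventually constant on every closed arc not containing $\xi_+$.*

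*Proof.* We have $\Delta(w_n\mathbf 1,w_{n+1}\mathbf 1)=w_n\mathrm{Br}(g_{n+1}^{-1})$. Since $\eta_n$ and $g_{n+1}$ are independent,
$$\sum_n\mathbb P\Bigl(d\bigl(\eta_n,\mathrm{Br}(g_{n+1}^{-1})\bigr)\le e^{-cn}\Bigr)\le\mathbb E\sum_n\min\bigl(1,\,2|\mathrm{Br}(g_1)|e^{-cn}\bigr).$$
The inner sum on the right is $O(1+\log(1+|\mathrm{Br}(g_1)|))$, so the expectation is finite.

Let $K$ be a closed arc containing $\xi_-$ but not $\xi_+$. The arc $w_n^{-1}K$ contains $\eta_n$. By Lemma 7 and the Borel–Cantelli lemma, it misses $\mathrm{Br}(g_{n+1}^{-1})$ for all large $n$. ∎

Thus $C_+=\lim w_n\mathbf 1$ exists, and $\operatorname{supp}C_+$ can accumulate only at $\xi_+$. The action (2) commutes with pointwise limits, so $C_+$ defines a $\mu$-boundary.

The same argument for $\check\mu$ gives a configuration $C_-$. It depends only on $(g_k)_{k\le0}$, and its support can accumulate only at $\xi_-$. Put
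$$D=\Delta(C_-,C_+).$$
By (1), $D=w_n(D\circ\theta^n)$. The set $D$ can accumulate only at $\xi_+$ and $\xi_-$.

**Lemma 9.** *Almost surely $D$ accumulates at $\xi_+$. Hence $\xi_+$ is the unique accumulation point of $\operatorname{supp}C_+$. By symmetry, $\xi_-$ is the unique accumulation point of $\operatorname{supp}C_-$.*

*Proof.* Suppose that $D=\varnothing$ almost surely. Then the independent variables $C_+$ and $C_-$ both equal one deterministic configuration $C$. It is $G$-invariant by (1). Its support is finite because $\xi_+\ne\xi_-$. By Lemma 6, this contradicts topological nonfreeness.

So there are $z\in\Sigma$ and $\delta>0$ such that the event $\{z\in D,\ d(z,\xi_-)\ge\delta\}$ has positive probability. By ergodicity, almost every $\theta$-orbit visits this event at infinitely many times $n$. At those times $w_nz\in D$, and $w_nz\to\xi_+$ along them by (3). Since $\xi_+\notin\Sigma$, the set $D$ accumulates at $\xi_+$. The support of $C_-$ does not accumulate there, so the support of $C_+$ does. ∎

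### 4.3 Proof of Theorem 3

As in Kaimanovich's strip method [K1], we use the pair $(C_-,C_+)$ to confine $w_n$ to a small set.

For $I\subset S^1$, let $S_I(C,C')$ be the configuration equal to $C$ on $I$ and to $C'$ off $I$. By (2),
$$gS_I(C,C')=S_{gI}(gC,gC').\tag{5}$$

**A good event.** Fix disjoint closed arcs $A=[p,q]$ and $A'$ with nonempty interiors. With positive probability, $\xi_+\in\operatorname{int}A$ and $\xi_-\in A'$. On that event $S_A(C_-,C_+)$ has finite support, and $D\cap A$ is infinite.

There are only countably many finitely supported configurations, finite subsets of $\Sigma$, and arcs with rational endpoints. We can therefore fix, in turn,

* a finitely supported configuration $C_0$, and the number $k=4|\operatorname{supp}C_0|+3$,
* distinct points $z_1,\dots,z_k\in A\cap\Sigma$,
* an open arc $U\subset A\setminus\{z_1,\dots,z_k\}$, and
* an integer $M$,

such that the event $E$ defined by the following conditions has positive probability:
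$$
\begin{gathered}
\xi_+\in U,\qquad \xi_-\in A',\qquad S_A(C_-,C_+)=C_0,\qquad z_1,\dots,z_k\in D,\\
|A\cap\operatorname{supp}C_-|\le M,\qquad|\operatorname{supp}C_+\setminus U|\le M .
\end{gathered}
$$
By Lemma 9, $E$ is determined by $(C_-,C_+)$. By Lemma 6,
$$g\mapsto(gC_0,gz_1,\dots,gz_k)\quad\text{is injective on }G.\tag{6}$$

Fix $\varepsilon>0$, put $N=N(n)=\lceil e^{\varepsilon n}\rceil$, and define
$$E_n=E\cap\theta^{-n}E\cap\{w_nA\subset A\}\cap\{2M+|\mathrm{Br}(w_n)|\le N\}.$$
We claim that
$$\mathbb P(E_n)\to\mathbb P(E)^2>0.\tag{7}$$

The shift is mixing, so $\mathbb P(E\cap\theta^{-n}E)\to\mathbb P(E)^2$. On this intersection $\eta_n\in A'$ and $\xi_+\in\operatorname{int}A$. By (3), the part of it where $w_nA\not\subset A$ has probability tending to $0$. Finally, the logarithmic moment and Borel–Cantelli give $|\mathrm{Br}(g_j)|\le e^{\varepsilon j/2}$ for all large $j$, almost surely. Hence $|\mathrm{Br}(w_n)|\le\sum_{j=1}^n|\mathrm{Br}(g_j)|=o(N)$. This proves (7).

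**Counting the possibilities for $w_n$.** On $E$, the only accumulation point of $D$ in $A$ is $\xi_+$. List $D\cap[p,\xi_+)$ as $l_1,l_2,\dots$, in order from $p$ towards $\xi_+$. List $D\cap(\xi_+,q]$ as $l'_1,l'_2,\dots$, in order from $q$ towards $\xi_+$. One of the lists may be finite or empty. Both depend only on $(C_-,C_+)$.

Now suppose $E_n$ occurs. Then $\xi_+\in w_nU\subset w_nA\subset A$. Comparing successively the configurations $C_-$, $\mathbf 1$, $w_n\mathbf 1$ and $C_+$ gives
$$D\subset\operatorname{supp}C_-\ \cup\ \mathrm{Br}(w_n^{-1})\ \cup\ w_n\operatorname{supp}(C_+\circ\theta^n).$$
Consequently
$$|D\cap(A\setminus w_nU)|\le M+|\mathrm{Br}(w_n)|+M\le N.$$
Both $w_nU$ and $w_nA$ are subarcs of $A$ containing $\xi_+$. So each of the sets $D\cap(A\setminus w_nU)$ and $D\cap(A\setminus w_nA)$ consists of an initial segment of each list, of length at most $N$. This has two consequences.

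1. Each $w_nz_i$ lies in $D\cap(A\setminus w_nU)$. It is therefore among the first $N$ terms of one of the lists.
2. By (1) and (5), $w_nC_0=S_{w_nA}(C_-,C_+)$. This configuration is obtained from $C_0=S_A(C_-,C_+)$ by substituting the values of $C_+$ on $D\cap(A\setminus w_nA)$. Given $(C_-,C_+)$, it has at most $(N+1)^2$ possible values.

By (6), there is a set $R_n\subset G$, depending measurably on $(C_-,C_+)$ and empty off $E$, such that
$$|R_n|\le(N+1)^2(2N)^k,\qquad E_n\subset\{w_n\in R_n\}.$$

**Conclusion.** Let $h$ be the constant of (F2) for the boundary point $C_+$, and suppose $h>0$. The number $k$ does not depend on $\varepsilon$, so we may take $(k+2)\varepsilon<h/2$.

Since $C_-$ is independent of $(w_n,C_+)$, the conditional law of $w_n$ given $(C_-,C_+)$ is $p_n^{C_+}$. Therefore
$$\mathbb P(E_n)\le\mathbb P\bigl(p_n^{C_+}(w_n)>e^{-hn/2}\bigr)+(N+1)^2(2N)^k e^{-hn/2}\longrightarrow0 .$$
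This contradicts (7). So $h=0$, and by (F2) the breakpoint boundary is the Poisson boundary. ∎

## 5. Measures of arbitrary entropy

### 5.1 Proof of Theorem 4(a)

The "only if" direction is (F4). For the converse, let $o\in X$ have amenable stabilizer $G_o$, and fix a metric on $X$. The construction combines the Følner set method of [KV] with record times, as used in [FHTV, EK, A1].

We begin with a standard consequence of strong proximality.

**Lemma 10.** *For every open $U\ni o$ and every $\varepsilon>0$, there is a finitely supported probability measure $\sigma$ on $G$ such that $\sigma\{s:sx\in U\}>1-\varepsilon$ for all $x\in X$.*

*Proof.* Take a continuous $\phi$ with $0\le\phi\le1_U$ and $\phi(o)=1$. It suffices to show that the convex hull of $\{\phi\circ s:s\in G\}$ meets the open convex set $\{f\in C(X):\min f>1-\varepsilon\}$.

If it does not, Hahn–Banach separation gives a probability measure $\lambda$ on $X$ with $\int\phi\,d(s\lambda)\le1-\varepsilon$ for all $s\in G$. This is impossible, since strong proximality and minimality put $\delta_o$ in the closure of $G\lambda$. ∎

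**The measure.** Let $\gamma_1,\gamma_2,\dots$ list the elements of $G$, and put $\varepsilon_k=2^{-k}$. Let $(\alpha_k)_{k\ge1}$ be the probability vector proportional to $(2^{-k^2})$. Choose integers $n_k$ with $n_k\alpha_k\to\infty$.

We define finitely supported probability measures $\mu_k$ inductively. Let $A_k$ be the finite set of products of at most $n_k$ elements of $\bigcup_{j<k}\operatorname{supp}\mu_j$, including the empty product. Make the following choices.

1. By amenability, choose a finitely supported probability measure $\lambda_k$ on $G_o$ with $\|h\lambda_k-\lambda_k\|_1\le\varepsilon_k$ for all $h\in G_o\cap A_k^{-1}A_k$.
2. Choose $0<r_k<\varepsilon_k$ so that distinct points of $A_ko$ are more than $2r_k$ apart.
3. Choose an open $U_k\ni o$ with $vhU_k\subset \mathrm{Ball}(vo,r_k)$ for all $v\in A_k$ and $h\in\operatorname{supp}\lambda_k$.
4. Choose $\sigma_k$ by applying Lemma 10 to $U_k$ and $\varepsilon_k$.

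Set
$$\mu_k=(1-\varepsilon_k)\,\lambda_k*\sigma_k+\varepsilon_k\delta_{\gamma_k},\qquad\mu=\sum_k\alpha_k\mu_k,\qquad \kappa_k=\frac{\sum_{j\ge k}\alpha_j\mu_j}{\sum_{j\ge k}\alpha_j}.$$
The measure $\mu$ has full support, and $\|\kappa_k-\lambda_k*\sigma_k\|_1\to0$. So there are numbers $\delta_k\to0$ such that, for all $v,v'\in A_k$ and every probability measure $\nu$ on $X$,
$$(v\kappa_k*\nu)\bigl(\mathrm{Ball}(vo,r_k)\bigr)\ge1-\delta_k,\tag{8}$$
$$\|v\kappa_k-v'\kappa_k\|_1\le\delta_k\quad\text{whenever }vo=v'o.\tag{9}$$

**Record times.** Generate each increment $g_i$, $i\ge1$, by choosing a *level* $j$ with probability $\alpha_j$ and then sampling from $\mu_j$. Let $\tau_k$ be the first time at which the level is at least $k$. Put $u_k=w_{\tau_k-1}$. Let $\mathcal G_k$ be the $\sigma$-algebra generated by the finite sequence of levels and increments before time $\tau_k$.

The $\mathcal G_k$ increase. Since $\tau_k\to\infty$ almost surely, together they generate all the increments. We also have
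$$\mathbb P(u_k\in A_k)\ge\mathbb P(\tau_k\le n_k)\to1.$$
Given $\mathcal G_k$, the increment $g_{\tau_k}$ has law $\kappa_k$. The later increments are independent of it and are i.i.d. with law $\mu$.

**$X$ is a $\mu$-boundary.** Let $\nu$ be any stationary probability measure on $X$. By martingale convergence, $w_n\nu$ converges almost surely to a random measure with mean $\nu$. By (8),
$$(w_{\tau_k}\nu)\bigl(\mathrm{Ball}(u_ko,r_k)\bigr)\to1\quad\text{in probability}.$$
The limit measure is therefore a point mass $\delta_\xi$, and $u_ko\to\xi$ in probability. So $(X,\nu)$ is a $\mu$-boundary. Since $\xi$ does not depend on $\nu$, the stationary measure is unique.

Let $q_k(\xi)$ be the point of $A_ko$ nearest to $\xi$, with ties broken in a fixed order. The conditional law of $\xi$ given $\mathcal G_k$ is $u_k\kappa_k*\nu$. By (8) and the choice of $r_k$,
$$\mathbb P\bigl(q_k(\xi)=u_ko\bigr)\to1.\tag{10}$$

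**Maximality.** Let $b\in B$ be the Poisson boundary point of the walk, and let $f:B\to[-1,1]$ be measurable. By martingale convergence, almost surely
$$f(b)=\lim_k\mathbb E[f(b)\mid\mathcal G_k]=\lim_k\int f\,d(u_k\kappa_k*\nu_B).$$
By (9), there is a function $\psi_k$ on $A_ko$ such that the last integral is within $\delta_k$ of $\psi_k(u_ko)$ whenever $u_k\in A_k$. By (10), $\psi_k(q_k(\xi))\to f(b)$ in probability.

Thus every bounded function of $b$ is a function of $\xi$. So $(X,\nu)$ is the Poisson boundary. ∎

### 5.2 Proof of Theorem 4(b)

By part (a), it suffices to construct a group of the stated kind with one amenable point stabilizer. The construction is in the spirit of Le Boudec's groups acting on trees with almost prescribed local action [LB].

Let $\Gamma\le\mathrm{PSL}_2(\mathbb R)$ be the fundamental group of a closed orientable hyperbolic surface, acting on $S^1=\partial\mathbb H^2$. Fix a simple closed geodesic on the surface, and call its lifts to $\mathbb H^2$ *leaves*. The complementary *regions* are the vertices of a tree whose edges are the leaves. The stabilizer $\Gamma_\ell$ of a leaf $\ell$ is infinite cyclic and preserves both adjacent regions.

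For a region $R$, let $\partial R\subset S^1$ be the set of endpoints of the leaves bounding $R$. It is infinite and lies in a proper closed arc. The union of the sets $\partial R$ is dense in $S^1$.

Choose a leaf $\ell_0$ and a generator $\gamma$ of $\Gamma_{\ell_0}$. Let $t$ equal $\gamma$ on one of the two arcs bounded by the endpoints of $\ell_0$, and the identity on the other. Put
$$G=\langle\Gamma,t\rangle .$$
This group is finitely generated and piecewise projective. It is minimal and proximal because it contains $\Gamma$. It is topologically nonfree because it contains $t$.

**Local data.** Every $g\in G$ permutes the leaves, through their endpoints, and acts on the tree. For each region $R$ there is a unique $g_R\in\Gamma$ agreeing with $g$ on $\partial R$, and
$$gR=g_RR,\qquad (fg)_R=f_{gR}\,g_R .$$
These properties hold for elements of $\Gamma$ and for $t^{\pm1}$, and they pass to products.

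Let $\mathrm{Sing}(g)$ be the set of edges whose two endpoints $R,R'$ satisfy $g_R\ne g_{R'}$. Then
$$\mathrm{Sing}(fg)\subset\mathrm{Sing}(g)\cup g^{-1}\mathrm{Sing}(f).\tag{11}$$
Since $\mathrm{Sing}(t^{\pm1})=\{\ell_0\}$, every $\mathrm{Sing}(g)$ is finite.

**An amenable stabilizer.** Choose $o\in S^1$ that is fixed by no nontrivial element of $\Gamma$. This excludes only countably many points, among them all endpoints of leaves.

Away from finitely many endpoints of leaves, each $g\in G$ agrees locally with an element of $\Gamma$. So every $g\in G_o$ is the identity near $o$.

Let $L\le G_o$ be finitely generated. We show that $L$ is solvable. It fixes an open arc pointwise. This arc contains $\partial R_0$ for some region $R_0$, since $\Gamma$ can move any proper closed arc into it. Thus $g_{R_0}=1$ for all $g\in L$, and $L$ fixes the vertex $R_0$.

Choose $n$ so that the ball of radius $n$ about $R_0$ contains the singular edges of a finite symmetric generating set of $L$. This ball is $L$-invariant. By (11), it contains $\mathrm{Sing}(g)$ for every $g\in L$. Define subgroups
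$$L_j=\{g\in L:\ g_R=1\text{ whenever }\mathrm{dist}(R,R_0)\le j\}.$$
Then $L_0=L$. An element $g\in L_n$ has $g_R=1$ for every region $R$, so it fixes a dense subset of $S^1$. Hence $L_n$ is trivial.

Let $R$ be a region at distance $j+1$ from $R_0$, and let $\ell(R)$ be the edge leading from $R$ towards $R_0$. Every $g\in L_j$ fixes both endpoints of the leaf $\ell(R)$. So $g_R\in\Gamma_{\ell(R)}$ and $gR=R$. It follows that
$$L_j\to\prod_{\mathrm{dist}(R,R_0)=j+1}\Gamma_{\ell(R)},\qquad g\mapsto(g_R)_R,$$
is a homomorphism to an abelian group, with kernel $L_{j+1}$. Hence $L$ is solvable.

Thus $G_o$ is locally solvable, and so it is amenable. Part (a) gives a fully supported measure on $G$ whose Poisson boundary is the circle. By Corollary 2, this measure has infinite entropy. ∎
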